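\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}

\begin{document}
\title{Skew linear groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Platonov proved that a linear group of finite rank is soluble-by-finite. We show that over division rings this fails already in degree one. For every odd prime $p$ and every characteristic other than $p$, there is a division ring whose multiplicative group contains an infinite two-generator group with all proper subgroups finite cyclic $p$-groups. We also give a torsion-free example whose group algebra over any field embeds in a division ring.
\end{abstract}
\maketitle

A classical theorem of Platonov states that a linear group of finite rank over a field is soluble-by-finite \cite{plat}. Here a group has rank at most $r$ if each of its finitely generated subgroups has a generating set of size $r$. N.~S.~Chernikov showed that a matrix group of finite rank over any commutative ring has a hyperabelian subgroup of finite index \cite{chern}. In this paper we ask what happens for skew linear groups, that is, matrix groups over division rings \cite{sw}. As far as we know, it has been open whether a finitely generated skew linear group of finite rank must be soluble-by-finite.

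Lichtman showed that the Tits alternative fails over division rings \cite{licht}. Many counterexamples of this kind come from the theorem of Mal'cev and Neumann that orderable groups embed in division rings. For our question this is of no help, because it is an open problem whether orderable groups of finite rank are soluble \cite[Problem 3.10]{bgkm}. The standard finitely generated groups of finite rank that are not soluble-by-finite are the monsters of Olshanskii, in which every proper subgroup is cyclic \cite{olsh}. We will show that groups of this kind occur in division rings.

\begin{theorem}\label{main}
Let $p$ be an odd prime. In every characteristic other than $p$ there is a division ring whose multiplicative group contains an infinite two-generator group all of whose proper subgroups are finite cyclic $p$-groups.
\end{theorem}

Such a group has rank $2$ and satisfies both the maximal and the minimal condition on subgroups, yet it is neither soluble-by-finite nor locally finite. By contrast, every finite subgroup of a division ring of positive characteristic is cyclic \cite{her}. Our second result is a torsion-free counterpart.

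\begin{theorem}\label{second}
There is a non-abelian torsion-free group $G$ with all proper subgroups cyclic such that, for every field $K$, the group algebra $KG$ embeds in a division ring.
\end{theorem}

As in \cite{olsh93}, our groups are limits of hyperbolic groups. In Theorem \ref{main} we also pass to a central extension of the type introduced by Adian \cite{adian}. The division rings come from theorems of Agol \cite{agol}, Schreve \cite{schreve} and Kropholler, Linnell and Moody \cite{klm}. These apply provided that every group in the sequence acts properly and cocompactly on a CAT(0) cube complex, and most of our work goes into arranging this.

Wise's method of continuing walls across relators \cite{wise04,wise21,fw} is not enough by itself. The limit is to have no free non-abelian subgroups, so sooner or later we must impose relations inside the stabilizer of any given wall. We therefore carry along an infinite sequence of wall systems, in which any given element stabilizes a wall in only finitely many systems. These are obtained by switching between walls, as in the bending of Fioravanti and Hagen \cite{fh}. The switches are chosen by the Lov\'asz Local Lemma, as in the theory of non-repetitive colourings \cite{aghr}.

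\medskip

We begin with the algebraic part. We call a group \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. Such groups are residually finite and virtually torsion-free. We need the following two results.

\smallskip
\noindent(F) Every homomorphism from a torsion-free virtually special group to a finite group factors through a torsion-free elementary amenable group (\cite{schreve}, see also \cite[Section 3]{fst}).

\smallskip
\noindent(M) Let $K*\Gamma$ be a crossed product of a field with an elementary amenable group whose finite subgroups have bounded order. Then $K*\Gamma$ has an Artinian classical ring of quotients $Q$. The Grothendieck group of finitely generated $Q$-modules is generated by the modules induced from the subrings $K*B$ with $B\le\Gamma$ finite \cite[Lemma 4.1]{klm}.
\smallskip

The way in which we combine them goes back to Linnell and Schick \cite{ls}. The torsion-free case of the next lemma is known \cite{schreve,fsp}.

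\begin{lemma}\label{ring}
Let $E$ be a virtually special group, $S$ a finite subset of $E$ and $K$ a field.

{\rm(i)} If $E$ is torsion-free, then there is a homomorphism from $E$ to the multiplicative group of a division $K$-algebra under which the elements of $S$ become linearly independent over $K$.

{\rm(ii)} Let $p$ be an odd prime, and suppose that the roots of unity of $p$-power order in $K$ form a finite group $Z\neq1$. Suppose that $Z$ is identified with a central subgroup of $E$ containing all elements of prime order. Then there is a homomorphism from $E$ to the multiplicative group of a division $K$-algebra that is injective on $S$.
\end{lemma}
\begin{proof}
In case (i) put $Z=1$. Choose a torsion-free normal subgroup $H$ of finite index in $E$ such that $S$ embeds in $E/H$. For each torsion-free subgroup $T$ with $H\le T\le E$, result (F) gives a normal subgroup $U_T$ of $T$ such that $U_T\le H$ and $T/U_T$ is torsion-free elementary amenable. Let $U$ be the intersection of the finitely many conjugates of the subgroups $U_T$, and put $\Gamma=E/U$. Then $H/U$ is torsion-free elementary amenable. Hence $\Gamma$ is elementary amenable, its finite subgroups have bounded order, and $Z$ embeds in $\Gamma$.

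Let $xU\in\Gamma$ have prime order. Then $x\notin H$, and $H$ has prime index in $T=\langle H,x\rangle$. If $T$ were torsion-free, $xU_T$ would be a nontrivial element of finite order in $T/U_T$. So $T$ contains an element of prime order, and therefore $T\le ZH$. As $ZH/U=Z\times H/U$, we get $xU\in Z$. Thus $\Gamma$ is torsion-free in case (i). In case (ii) every finite subgroup of $\Gamma$ is a $p$-group with at most one subgroup of order $p$, and so is cyclic.

Let $\Lambda$ be the quotient of $K\Gamma$ obtained by identifying $Z\le\Gamma$ with $Z\le K^\times$. It is a crossed product $K*(\Gamma/Z)$, and $\Gamma$ embeds in $\Lambda^\times$. In case (ii), if $B/Z$ is a finite subgroup of $\Gamma/Z$, then
$$K*(B/Z)\cong K[t]/(t^{p^j}-\zeta)$$
for some $j$ and some generator $\zeta$ of $Z$. This is a field, because $p$ is odd and $\zeta$ is not a $p$th power in $K$. So in both cases all the induced modules in (M) are free. Hence the composition length of every finitely generated module over the ring of quotients $Q$ of $\Lambda$ is divisible by that of $Q$. Applying this to a simple module, we see that $Q$ is a division ring.
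\end{proof}

From now on $G$ is a quotient of the free group $F=\langle a,b\rangle$, with Cayley graph $X$ and word metric $d$. A geodesic from $x$ to $y$ is written $[x,y]$. For $h\in G$ put
$$Y(h,R)=\{x\in G\mid d(x,hx)\le R\}.$$
A group is \emph{elementary} if it is finite or virtually infinite cyclic. Suppose that $G$ is hyperbolic and all its elementary subgroups are cyclic. Then the centralizer $C(h)$ of each $h\ne1$ is cyclic. For $h$ of infinite order it is the maximal elementary subgroup containing $h$. For $h$ of finite order it is periodic, hence finite. Since $Y(h,R)$ is a finite union of cosets of $C(h)$, this set has at most linear growth.

A \emph{cut} is a nonempty set of edges of $X$ that every closed path traverses an even number of times. It \emph{separates} $x$ from $y$ if a path from $x$ to $y$ traverses it an odd number of times. The points of a cut are the endpoints of its edges. A \emph{wall system of multiplicity $q$} is a $G$-set $\W$ with a cut assigned equivariantly to each member, such that each edge belongs to at most $q$ members. The members are called walls; different walls may have the same cut. We write $\rho(x,y)$ for the number of walls separating $x$ from $y$, divided by $q$. This is an invariant pseudometric and $\rho\le d$.

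We call $G$ \emph{admissible} if it is hyperbolic, has no involutions, all its elementary subgroups are cyclic, and there are wall systems $\W_n$ $(n=1,2,\dots)$, with multiplicities $q_n$ and pseudometrics $\rho_n$, and constants $\kappa$ and $0<c\le1$ such that:
\begin{itemize}
\item[(W1)] the set of points of every wall of every $\W_n$ is $\kappa$-quasiconvex;
\item[(W2)] $\rho_n\ge cd$ for every $n$;
\item[(W3)] for every $R$ there is $M$ such that, for all sufficiently large $n$, the set $U\cap Y(h,R)$ has diameter at most $M$ whenever $U\in\W_n$ and $1\ne h\in G$.
\end{itemize}
The group $F$ is admissible: take single edges as the walls of every $\W_n$.

\begin{lemma}\label{cube}
If a hyperbolic group $G$ has a wall system satisfying {\rm(W1)} and {\rm(W2)}, then $G$ is virtually special. So is every extension of a finite central subgroup by $G$.
\end{lemma}
\begin{proof}
There are finitely many orbits of pairs consisting of a wall and one of its edges. So there are finitely many orbits of walls, and the stabilizer of a wall acts cocompactly on it and is quasiconvex. By Sageev's theorem, $G$ acts cocompactly on the CAT(0) cube complex dual to the cuts. By (W2) the action is proper (see \cite{sageev} and \cite[Sections 5 and 7]{hw}). An extension with finite kernel acts on the same complex. Finally, a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special \cite[Theorem 1.1]{agol}.
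\end{proof}

Fix an admissible group $G$ and an element $w\in G$ of infinite order. We consider relators $r$ of two types, depending on a large integer $m$.

\smallskip
\noindent\emph{Type I.} Here $C(w)=\langle w\rangle$, the number $m$ is odd, and $r=w^m$.

\smallskip
\noindent\emph{Type II.} Here $v,v'$ are fixed elements outside $C(w)$, and
$$r=w^{e_1}v\,w^{e_2}v\cdots v\,w^{e_m}v',\qquad e_i=m(m+i).$$

Let $\ell$ be the stable translation length of $r$; it tends to infinity with $m$. We write $O(1)$ for a quantity bounded in terms of $G$, its sequence of wall systems, $w$, $v$ and $v'$. We write $o(\ell)$ for a quantity whose ratio to $\ell$ tends to $0$ as $m\to\infty$, uniformly in $n$ and in all the points, walls and axes involved. The notation $\alpha\approx\beta$ means $\alpha-\beta=o(\ell)$. We always assume that $m$ is sufficiently large.

An \emph{axis} is a $G$-translate of the pair of fixed points of $r$ at infinity. We represent it by a geodesic line $A$ and write $r_A$ for the corresponding conjugate of $r$. Let $\pi_A(x)$ be the arc length coordinate of a point of $A$ nearest to $x$, oriented so that $\pi_A(r_Ax)=\pi_A(x)+\ell+O(1)$. Put
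$$d_A(x,y)=|\pi_A(x)-\pi_A(y)|.$$
We use the following standard facts without comment. Up to $O(1)$, the function $\pi_A$ is $1$-Lipschitz and is monotone along geodesics. If $d_A(x,y)$ exceeds a certain constant, then $[x,y]$ follows $A$ at distance $O(1)$ from the projection of $x$ to that of $y$.

\begin{lemma}\label{axes}
There is $n_0$, independent of $m$, such that the following holds for all $n\ge n_0$ and every axis $A$.

{\rm(a)} If $A'\ne A$ is an axis, then $\pi_A(A')$ has diameter $o(\ell)$. For type II we have $C(r)=\langle r\rangle$.

{\rm(b)} If $U\in\W_n$, then $\pi_A(U)$ has diameter $o(\ell)$.

{\rm(c)} Say that $U\in\W_n$ \emph{crosses} $A$ if it contains an odd number of edges of $A$. The walls crossing $A$ can be enumerated as $U_i$, $i\in\mathbb Z$, so that $C(r_A)$ acts by translating the indices, $r_AU_i=U_{i+k}$, and
$$\pi_A(U_i)-\pi_A(U_j)\approx(i-j)\ell/k\quad\text{whenever }|i-j|\le k.$$
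Here $k\to\infty$ as $m\to\infty$, uniformly in $n$.
\end{lemma}

In (c) and below, a set of diameter $o(\ell)$ stands for any of its elements. By (b), the notion of crossing does not depend on the line chosen to represent the axis.

\begin{proof}
We may assume that $r_A=r$. Let $L$ be a line joining the fixed points of $w$. Translates of $L$ with different pairs of ends have projections of diameter $O(1)$ on one another. This gives (a) for type I.

For type II, the path labelled $\cdots rrr\cdots$ consists of blocks $w^{e_i}$ joined by segments of bounded length, and consecutive blocks follow different translates of $L$. So the path is a quasigeodesic with constants $O(1)$ and lies within $O(1)$ of $A$. The blocks have length of order $m^2$, while $\ell$ has order $m^3$.

Suppose that $gA$ follows $A$ along six consecutive blocks. Each of the middle two has a long overlap with a block of $gA$, so these two blocks follow the same translate of $L$. Their lengths agree up to $O(1)$, since both measure how long the common segment follows that translate. Different exponents $e_i$ differ by at least $m$, so the two blocks have the same exponent. It follows that, for some $j$, the element $r^jg^{-1}$ stabilizes two different translates of $L$. Their stabilizers intersect trivially, so $g\in\langle r\rangle$. This proves (a).

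If $x,y$ are points of $U$ and $d_A(x,y)$ is large, then by (W1) the wall $U$ comes within $O(1)$ of every point of $A$ between the projections of $x$ and $y$. Points within $O(1)$ of $gL$ lie in $Y(gwg^{-1},R)$ with $R=O(1)$. Take $n_0$ from (W3) for this $R$. Then $d_A(x,y)=O(1)$ for type I. For type II the segment of $A$ in question cannot follow a whole block, so $d_A(x,y)=O(m^2)$. This proves (b).

By (b), the group $C(r)$ acts freely on the walls crossing $A$, and it has finitely many orbits. Also by (b), the number of these walls with $\pi_A(U)$ in an interval $[s,s']$ is
\begin{equation}\label{count}
q_n\bigl(\rho_n(A(s),A(s'))+o(\ell)\bigr).
\end{equation}
In particular such walls exist, by (W2). For type I, choose representatives $U_0,\dots,U_{f-1}$ of the $\langle w\rangle$-orbits with $\pi_A(U_i)\approx0$, and put $U_{i+jf}=w^jU_i$. Then (c) holds with $k=mf$.

For type II, note that $\rho_n$ is additive up to $O(1)$ along geodesics. Indeed, if $y\in[x,z]$, then by (W1) a wall separating $y$ from both $x$ and $z$ passes within $O(1)$ of $y$. Hence both $\rho_n(1,w^j)$ and $d(1,w^j)$ are linear in $j\ge0$ up to $O(1)$, and the ratio $\alpha$ of the slopes lies in $[c,1]$. Adding up $O(m)$ blocks we obtain $\rho_n(A(0),A(s))\approx\alpha s$ for $0\le s\le\ell$.

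Now choose representatives of the $\langle r\rangle$-orbits whose positions lie in $[0,\ell]$ up to $o(\ell)$. List them as $U_0,\dots,U_{k-1}$ in order of position, and put $U_{i+k}=rU_i$. By (\ref{count}) we have $k/q_n\approx\alpha\ell$ and $i/q_n\approx\alpha\pi_A(U_i)$ for $0\le i<k$. This gives (c).
\end{proof}

Next we quote the small cancellation theorem for hyperbolic groups. It goes back to Olshanskii \cite{olsh93}. The geometric form below is due to Delzant and Gromov \cite{dg}; see \cite[Section 6]{coulon14} for a detailed account, and \cite{coulon18} for the Greendlinger lemma (ii).

\begin{lemma}\label{sc}
For every $\varepsilon>0$ there is $\lambda>0$ with the following property. Let a non-elementary group $\Gamma$ act properly and cocompactly on a $\delta$-hyperbolic graph. Let $r\in\Gamma$ have stable length $\ell>0$, and suppose that $\langle r\rangle$ is normal in the stabilizer $S$ of the axis of $r$. Suppose that $\delta$ and the diameters of the projections of distinct axes on one another are at most $\lambda\ell$. Let $N$ be the normal closure of $r$. Then:

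{\rm(i)} $\Gamma/N$ is hyperbolic;

{\rm(ii)} for every vertex $x$ and every $1\ne g\in N$ there is an axis $A$ with $d_A(x,gx)\ge(1-\varepsilon)\ell$;

{\rm(iii)} every element of finite order in $\Gamma/N$ is the image of an element of finite order or of a conjugate of an element of $S$;

{\rm(iv)} if $|S:\langle r\rangle|$ is odd, $\Gamma$ has no involutions and all its elementary subgroups are cyclic, then $\Gamma/N$ has no involutions and all its elementary subgroups are cyclic.
\end{lemma}

We assume from now on that $G$ is not cyclic. By Lemma \ref{axes}(a), Lemma \ref{sc} applies to our relators, and (ii) holds with the bound $\ell-o(\ell)$. Let $N$ be the normal closure of $r$, put $\bar G=G/N$, and let $\bar X=N\backslash X$ be its Cayley graph. For vertices $x,y$ of $X$, we write $\bar d(x,y)$ for the distance between their images in $\bar X$.

\begin{lemma}\label{dist}
{\rm(a)} If $\bar d(x,y)=d(x,y)$, then $d_A(x,y)\le\ell/2+O(1)$ for every axis $A$.

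{\rm(b)} If $d_A(x,y)\le0.6\ell$ for every axis $A$, then $\bar d(x,y)\ge d(x,y)/2$.
\end{lemma}
\begin{proof}
If (a) failed, one of $r_A^{\pm1}y$ would be closer to $x$ than $y$ is.

For (b) we prove that $\bar d(x,z)\ge d(x,z)/2$ for all vertices $z\in[x,y]$, by induction on $d(x,z)$. Let $gx$ be a point of the orbit $Nx$ nearest to $z$. We may assume that $g\ne1$, so that $d_A(x,gx)\ge\ell-o(\ell)$ for some $A$. Put $\alpha=d_A(x,z)$. Then $\alpha\le0.6\ell+O(1)$, and $d_A(z,gx)\le\ell/2+O(1)$ by (a). Hence $\pi_A(z)$ lies between $\pi_A(x)$ and $\pi_A(gx)$, and
$$\alpha\ge\ell/2-o(\ell),\qquad d_A(z,gx)\ge\ell-\alpha-o(\ell).$$
Choose $u\in[x,z]$ within $O(1)$ of the projection of $x$ on $A$. Some $u'\in[z,gx]$ lies within $o(\ell)$ of one of $r_A^{\pm1}u$. We have
$$d(z,u)\approx d(z,A)+\alpha,\qquad d(z,u')\approx d(z,A)+\ell-\alpha.$$
Since $\bar d(x,u)\le d(gx,u')+o(\ell)$ and $\ell-\alpha\ge\alpha/2+0.1\ell-O(1)$, we get
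$$\bar d(x,z)=d(gx,u')+d(u',z)\ge\bar d(x,u)+d(u,z)/2.$$
The induction hypothesis applied to $u$ completes the proof.
\end{proof}

\begin{lemma}\label{cent}
Let $1\ne h\in G$ be fixed. If $m$ is large enough, then $h\notin N$ and the centralizer of $hN$ in $\bar G$ is the image of $C(h)$.
\end{lemma}
\begin{proof}
In this proof the error terms may depend on $h$. The first claim follows from Lemma \ref{sc}(ii). Let $g$ be a shortest preimage of an element commuting with $hN$, and suppose that $gh\ne hg$. Then $d_A(gh,hg)\ge\ell-o(\ell)$ for some $A$. We have $\pi_A(gh)\approx\pi_A(g)$ and $\pi_A(h)\approx\pi_A(1)$. So Lemma \ref{dist}(a) gives
$$d_A(1,g)\approx d_A(h,hg)\approx\ell/2.$$
Thus $[1,g]$ follows both $A$ and $h^{-1}A$ for a length $\approx\ell/2$, starting in both cases at distance $\approx d(1,A)$ from $1$. By Lemma \ref{axes}(a), the element $h$ stabilizes $A$, so it commutes with $r_A$. Therefore $\pi_A(hg)\approx\pi_A(g)\approx\pi_A(gh)$, a contradiction.
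\end{proof}

We now construct walls for $\bar G$. Put $\eta=c/64$, fix $n\ge n_0$, and let $\V=\W_n\times\{0,1,2,3\}$ consist of four labelled copies of $\W_n$. Enumerate the walls crossing the axis of $r$ as in Lemma \ref{axes}(c), and transport the enumeration to the other axes by $G$. Put $s=\lfloor\eta k\rfloor$ and $s'=\lfloor k/2\rfloor$. For each axis $A$ and each $i$ modulo $k$, we say that the $\langle r_A\rangle$-orbits of
$$(U_i,0),\quad(U_{i+s},1),\quad(U_{i+s'},2),\quad(U_{i+s+s'},3)$$
form a \emph{junction} on $A$. Every member of $\V$ crossing $A$ belongs to exactly one junction on $A$, and $G$ permutes the junctions.

Join each junction by an edge to each of its members, and let $\Theta$ be the quotient of this bipartite graph by $N$. The vertices of $\Theta$ coming from $\V$ are called \emph{pieces}. The others are still called junctions, and each has four edges, labelled $0,1,2,3$. The edges and points of a piece in $\bar X$ are the images of those of any member of $\V$ representing it.

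A path in $\Theta$ will always join two pieces and have no backtracking. It lifts to a \emph{chain}
$$V_0,\ A_1,\ V_1,\ \dots,\ A_j,\ V_j,$$
where $V_{i-1},V_i\in\V$ belong to a junction on $A_i$, and $A_i\ne A_{i+1}$. We choose each $V_i$ in its $\langle r_{A_i}\rangle$-orbit so that its index differs from that of $V_{i-1}$ by at most $k/2$. By Lemma \ref{axes}(c), the \emph{gap} $|\pi_{A_i}(V_i)-\pi_{A_i}(V_{i-1})|$ is then $\approx\eta\ell$ if the two labels are $0,1$ or $2,3$. In the other cases it is $\approx\ell/2$ or $\approx(1/2-\eta)\ell$.

\begin{lemma}\label{chain}
Let $x$ and $y$ be points of the first and last walls $V_0$ and $V_j$ of a chain. Then
$$\pi_{A_i}(x)\approx\pi_{A_i}(V_{i-1}),\qquad\pi_{A_i}(y)\approx\pi_{A_i}(V_i)\qquad(1\le i\le j),$$
and $d_A(x,y)\approx0$ for every other axis $A$. The errors do not depend on $j$. Moreover, the components of $\Theta$ are trees, each member of $\V$ embeds in $\bar X$, and distinct pieces of one component have no common point.
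\end{lemma}
\begin{proof}
We first observe that, for distinct axes $A,A'$ and any vertex $z$,
\begin{equation}\label{behr}
|\pi_A(z)-\pi_A(A')|\ge\eta\ell/3\quad\text{implies}\quad\pi_{A'}(z)\approx\pi_{A'}(A).
\end{equation}
Indeed, the geodesic from $z$ to its projection on $A'$ then passes within $O(1)$ of $A$, and $\pi_{A'}$ is constant up to $O(1)$ on this geodesic.

The formula for $\pi_{A_1}(x)$ is Lemma \ref{axes}(b). Suppose that it holds for $\pi_{A_i}(x)$. Since $V_i$ meets both $A_i$ and $A_{i+1}$, we have
$$\pi_{A_i}(A_{i+1})\approx\pi_{A_i}(V_i),\qquad\pi_{A_{i+1}}(A_i)\approx\pi_{A_{i+1}}(V_i).$$
Now (\ref{behr}) gives the formula for $\pi_{A_{i+1}}(x)$. The previous error is used only to check the hypothesis of (\ref{behr}), so the errors do not accumulate. The formulas for $y$ are symmetric.

Let $A$ be any other axis. For each $i$, the number $\pi_{A_i}(A)$ differs by at least $\eta\ell/3$ from one of $\pi_{A_i}(x)$, $\pi_{A_i}(y)$. By (\ref{behr}), each term of the sequence
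$$\pi_A(x),\ \pi_A(A_1),\ \dots,\ \pi_A(A_j),\ \pi_A(y)$$
is within $o(\ell)$ of the first or the last term. Neighbouring terms differ by $o(\ell)$, by Lemma \ref{axes}(a) and (b). Hence $d_A(x,y)\approx0$.

Lemma \ref{dist}(b) now gives $\bar d(x,y)\ge d(x,y)/2$. For $j=0$ this shows that $V_0$ embeds in $\bar X$. For $j\ge1$ we have $x\ne y$, so the images of $x$ and $y$ are distinct. Thus the end pieces of a nontrivial path are disjoint, and in particular there are no cycles.
\end{proof}

A \emph{resolution} is a choice, at each junction of $\Theta$, of one of the two pairings $\{02,13\}$ and $\{03,12\}$ of its edges. Given a resolution, split each junction accordingly into two vertices of valency two. We call the components of the resulting graph \emph{new walls}. To a new wall we assign the union of the edge sets of its pieces in $\bar X$.

\begin{lemma}\label{new}
For every resolution, the new walls are cuts of $\bar X$, and each edge belongs to at most $4q_n$ of them. They are $\bar\kappa$-quasiconvex, with $\bar\kappa$ independent of $n$ and of the resolution. Two vertices at distance $t$ in $\bar X$ are separated by at least $4q_n\cdot ct/2$ new walls.
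\end{lemma}
\begin{proof}
Let $W$ be a new wall. For vertices $x,y$ of $X$, let $f(x,y)$ be the number, modulo $2$, of members of $\V$ that lie over $W$ and separate $x$ from $y$. By Lemma \ref{chain}, it is the parity of the number of times that the image of a path from $x$ to $y$ traverses $W$. The map $g\mapsto f(x,gx)$ is a homomorphism $N\to\mathbb Z/2$.

The contribution of an $\langle r_A\rangle$-orbit in $\V$ to $f(x,r_Ax)$ is a telescoping sum, equal to $1$ exactly when the members of the orbit cross $A$. Such orbits over $W$ are paired off by the resolution. So the homomorphism vanishes on every $r_A$, and $W$ is a cut. The bound $4q_n$ is clear.

Join two points of $W$ by a path in $\Theta$, and lift it to a chain with points $x$ of $V_0$ and $y$ of $V_j$. By Lemma \ref{chain}, the geodesic $[x,y]$ passes within $o(\ell)$ of $V_{i-1}\cap A_i$ and of $V_i\cap A_i$ for each $i$. By (W1) it therefore lies within $\ell$ of $\bigcup V_i$. By Lemma \ref{dist}(b), applied to subsegments, its image in $\bar X$ is a $(2,0)$-quasigeodesic. Since $\bar X$ is hyperbolic, this gives $\bar\kappa$.

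It remains to count separating walls. Choose lifts $x,y$ of the two vertices with $d(x,y)=\bar d(x,y)=t$. At least $4q_nct$ members of $\V$ separate $x$ from $y$. Call such a member $V$ \emph{bad} if another one, $V'$, lies over the same new wall. The members that are not bad give distinct new walls separating the images of $x$ and $y$.

Let $V$ be bad, and choose points $u$ of $V$ and $u'$ of $V'$ on $[x,y]$. There is a chain from $V_0=V$ to $V_j=gV'$, with $g\in N$, all of whose gaps are at least $(1/2-\eta)\ell-o(\ell)$. For every $A$, both $d_A(u,u')$ and $d_A(u,gu')$ are at most $\ell/2+o(\ell)$, by Lemmas \ref{dist}(a) and \ref{chain}. We claim that $j\ge1$ and
\begin{equation}\label{long}
d_{A_1}(u,u')\ge(1/2-\eta)\ell-o(\ell).
\end{equation}

If $g=1$, then $j\ge1$ because $V\ne V'$, and (\ref{long}) follows from Lemma \ref{chain}. If $g\ne1$, then $d_A(u',gu')\ge\ell-o(\ell)$ for some $A$, and hence $d_A(u,u')\approx d_A(u,gu')\approx\ell/2$. So $A=A_i$ for some $i$. If $A=A_1$, the claim holds. Otherwise Lemma \ref{chain}, applied to the chain from $V_0$ to $V_{i-1}$, gives $\pi_{A_1}(A_i)\approx\pi_{A_1}(V_1)$. Since $[u,u']$ passes within $O(1)$ of $A_i$, we again obtain (\ref{long}).

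As $d_{A_1}(x,y)\le\ell/2+O(1)$, it follows from (\ref{long}) that $V$ contains an edge of $A_1$ whose coordinate is within $2\eta\ell$ of $\pi_{A_1}(x)$ or $\pi_{A_1}(y)$. Also $d_{A_1}(x,y)\ge\ell/3$. There are at most $4t/\ell$ axes $A$ with $d_A(x,y)\ge\ell/3$, because the corresponding subsegments of $[x,y]$ have pairwise overlaps $o(\ell)$. Hence the number of bad members is at most
$$(4t/\ell)\cdot8\eta\ell\cdot4q_n=4q_n\cdot ct/2,$$
and the lemma follows.
\end{proof}

We will use the Lov\'asz Local Lemma in the following form \cite[Lemma 5.1.1]{as}. Suppose that finitely many events $B$ are determined by independent random variables. Suppose that there are numbers $0<x_B<1$ with
$$\Pr(B)\le x_B\prod_{B'}(1-x_{B'}),$$
where $B'$ runs over the other events sharing a variable with $B$. Then with positive probability none of the events occurs.

\begin{proposition}\label{adm}
For all sufficiently large $m$, the group $\bar G$ is admissible.
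\end{proposition}
\begin{proof}
Fix a large $m$. By Lemma \ref{sc} we only need to find the wall systems. The resolution that always chooses $\{02,13\}$ is $\bar G$-invariant. So Lemmas \ref{new} and \ref{cube} show that $\bar G$ is residually finite. We will obtain (W3) by using other resolutions. In this proof the sets $Y(h,R)$ are taken in $\bar G$.

First we show that for each $R$ there are $M_R$ and $n_R\ge n_0$ such that, for $n\ge n_R$, every piece meets every $Y(h,R)$ with $h\ne1$ in a set of diameter at most $M_R$. Let $x,y$ be points of $V\in\V$ with images in $Y(h,R)$. Choose a preimage $g$ of $h$ with $d(x,gx)=\bar d(x,gx)\le R$. By Lemmas \ref{axes}(b) and \ref{dist}(a),
$$d_A(y,gy)\le d_A(y,x)+d_A(x,gx)+d_A(gx,gy)\le0.6\ell$$
for every $A$. Hence $d(y,gy)\le2R$ by Lemma \ref{dist}(b), and (W3) for $G$ bounds $d(x,y)$.

Call a path in $\Theta$ \emph{$R$-periodic} if there is $1\ne h\in\bar G$ such that any two consecutive pieces of the path contain points of $Y(h,R)$ at distance at most $\ell$ from each other. We claim that, for $n\ge n_R$, a given junction lies on at most $C_Rj^2$ such paths with $j$ junctions, where $C_R$ does not depend on $n$.

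Indeed, the image of an axis in $\bar X$ is bounded. By Lemmas \ref{chain} and \ref{dist}(b), two points at distance at most $\ell$ in consecutive pieces lie at bounded distance from the image of the axis between them. So, after translating the given junction to the axis of $r$, we may assume that $h$ lies in a finite set depending only on $R$. The two end pieces of the path contain points of $Y(h,R)$ whose distance from $1$ is at most $j(\ell+M_R)$ plus a constant. As $Y(h,R)$ has at most linear growth, the number of choices for each point is at most a constant times $j$. By Lemma \ref{chain}, the two points determine the end pieces and hence the path. This proves the claim.

Choose positive integers $j_R$ $(R=1,2,\dots)$ such that
$$\sum_RC_R\,j_R^2\,(3/4)^{j_R}\le1/4.$$
Now fix $n$. Call a path \emph{forbidden} if it is $R$-periodic and has exactly $j_R$ junctions for some $R\le n$ with $n_R\le n$. The images of the axes along a forbidden path lie at bounded distance from one another. By residual finiteness, $\bar G$ has a normal subgroup $H$ of finite index such that the junctions of any forbidden path lie in distinct $H$-orbits. There are finitely many $H$-orbits of junctions. Choose a pairing for each of them, independently and uniformly at random.

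For each $H$-orbit of forbidden paths with $j_R$ junctions, let $B$ be the event that these paths lie within new walls. Then $\Pr(B)\le2^{-j_R}$. Put $x_B=(3/4)^{j_R}$. The product of the numbers $1-x_{B'}$ over all events involving a given variable is at least $3/4$. Hence
$$x_B\prod_{B'}(1-x_{B'})\ge(9/16)^{j_R}\ge\Pr(B).$$
By the Local Lemma there is an $H$-invariant resolution in which no new wall contains a forbidden path. Its finitely many $\bar G$-translates have the same property. Let $\bar\W_n$ be the disjoint union of their sets of new walls, with multiplicity $4q_n$ times the number of translates. By Lemma \ref{new}, the systems $\bar\W_n$ satisfy (W1) and (W2) with constants $\bar\kappa$ and $c/2$.

Finally, let two points of a wall of $\bar\W_n$ lie in $Y(h,R)$ with $h\ne1$, and consider the chain joining them. We saw in the proof of Lemma \ref{new} that the images of $V_{i-1}\cap A_i$ and $V_i\cap A_i$ lie at bounded distance from a geodesic between the two points. By hyperbolicity they lie in $Y(h,R')$, where the integer $R'\ge R$ depends on $R$ but not on $n$ or $h$. So the corresponding path is $R'$-periodic. For large $n$ it therefore has fewer than $j_{R'}$ junctions, and the two points are at distance at most $j_{R'}(\ell+M_{R'})$. This proves (W3).
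\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We construct epimorphisms of admissible groups
$$F=G_0\to G_1\to G_2\to\cdots.$$
List in a single sequence all elements $x$ of $F$ and all triples $(x,y,t)$ with $x,y\in F$ and $t\in\{a,b\}$. At step $i$ we treat the $i$th item.

Suppose that the item is an element $x$ of infinite order in $G_i$. Let $w$ generate its centralizer, and impose a relator of type I in which $m$ is a power of $p$.

Suppose that the item is a triple $(x,y,t)$ and that $x,y$ do not commute in $G_i$. Then $H=\langle x,y\rangle\le G_i$ is not elementary. Choose $w\in H$ of infinite order and $v\in H\setminus C(w)$. Let $v'$ be one of $t$, $tv$ that lies outside $C(w)$, and impose a relator of type II. In the quotient $v'$, and hence $t$, belongs to the image of $H$.

In all other cases put $G_{i+1}=G_i$. By Proposition \ref{adm} and Lemma \ref{cent}, we can choose $m$ so that $G_{i+1}$ is admissible and so that every nontrivial element of length at most $i+4$ survives, with its centralizer mapping onto the new centralizer.

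Let $G$ be the direct limit. It is periodic, and it is non-abelian because $[a,b]$ survives. If $G$ were finite, it would be finitely presented and so equal to some $G_i$. It would then be cyclic. Thus $G$ is infinite. Any two non-commuting elements generate $G$, so its proper subgroups are abelian. The centralizer of a nontrivial element of $G$ is the image of its centralizer in some $G_i$, and so is cyclic. Therefore all proper subgroups of $G$ are finite cyclic.

Let $K$ be obtained from the prime field of the given characteristic by adjoining a primitive $p$th root of unity. The roots of unity of $p$-power order in $K$ form a finite cyclic group $Z=\langle z\rangle$. We define central extensions $E_i$ of $Z$ by $G_i$, starting with $E_0=F\times Z$. For a relator of type I put $\tilde r=\tilde w^mz^{-1}$, where $\tilde w\in E_i$ is a preimage of $w$. For type II let $\tilde r$ be any preimage of $r$. Let $E_{i+1}$ be the quotient of $E_i$ by the normal closure of $\tilde r$, or put $E_{i+1}=E_i$ if no relator was imposed.

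The group $E_i$ acts properly and cocompactly on the Cayley graph of $G_i$, and the stabilizer of the axis of $\tilde r$ is abelian. By Lemma \ref{sc}(ii), nontrivial elements of the normal closure of $\tilde r$ act nontrivially on this graph. So $Z$ embeds in $E_{i+1}$, and $E_{i+1}/Z=G_{i+1}$.

We show by induction that $Z$ contains every element of prime order in $E_i$. If this holds for $E_i$, then its finite subgroups are cyclic $p$-groups. Let $x\in E_{i+1}$ have prime order, and apply Lemma \ref{sc}(iii) to its image in $G_{i+1}$. Either $x$ lies in the image of a finite subgroup of $E_i$ containing $Z$, or the relator has type I and $x$ is conjugate into the image of $\langle\tilde w,z\rangle$. The latter image is generated by $\tilde w$, since $\tilde w^m=z$ in $E_{i+1}$. In both cases $x$ lies in a finite cyclic $p$-group containing $Z$. Thus $x\in Z$.

Let $E$ be the direct limit of the groups $E_i$. Then $E/Z=G$, and all finite subgroups of $E$ are cyclic $p$-groups. Let $S\le E$. If $SZ\ne E$, then $SZ$ is finite, and so $S$ is a finite cyclic $p$-group. If $SZ=E$, then $S$ contains an element $\tilde wz^j$ with $\tilde w$ coming from a step of type I. Its $m$th power $z^{1+jm}$ generates $Z$, whence $S=E$. Thus $E$ is an infinite group, generated by $a$ and $b$, whose proper subgroups are finite cyclic $p$-groups.

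Enumerate the elements of $E_0$, starting with $1$. By Lemmas \ref{cube} and \ref{ring}(ii), there are division $K$-algebras $D_i$ and homomorphisms $E_i\to D_i^\times$ that are injective on the image of the first $i$ elements. Let $D$ be the ultraproduct of the $D_i$ over a non-principal ultrafilter. It is a division ring containing $K$. The kernel of the induced homomorphism $E_0\to D^\times$ consists exactly of the elements that become trivial in some $E_i$. Hence $E$ embeds in $D^\times$.
\end{proof}

The torsion-free example needs only relators of the second type.

\begin{proof}[Proof of Theorem \ref{second}]
Carry out the construction of the groups $G_i$ using only the triples $(x,y,t)$. By Lemmas \ref{axes}(a) and \ref{sc}(iii), every $G_i$ is torsion-free. So the limit $G$ is torsion-free. As above, it is non-abelian and all its proper subgroups are cyclic.

Let $K$ be any field, and enumerate the elements of $F$, starting with $1$. By Lemmas \ref{cube} and \ref{ring}(i), there are division $K$-algebras $D_i$ and homomorphisms $G_i\to D_i^\times$ under which the distinct images in $G_i$ of the first $i$ elements become linearly independent over $K$. They induce a homomorphism from $KG$ to an ultraproduct of the $D_i$ over a non-principal ultrafilter. Every finite subset of $G$ has linearly independent image, so this homomorphism is injective.
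\end{proof}

\end{document}
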